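\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\pmp}{p{$.$}m{$.$}p{$.$}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\sI}{\mathrm{I}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\salg}{\sigma\text{-}\mathrm{alg}}
\newcommand{\Borel}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\given}{\mathbin{|}}

\begin{document}

\title{The subgroup formula fails for Rokhlin entropy}
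\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rokhlin entropy, subgroup formula, free groups, f-invariant, Ledrappier shift, parity check, spectral gap}
\subjclass[2020]{37A35, 37A15}

\begin{abstract}
We prove that Rokhlin entropy need not scale by the index when a free action is restricted to a finite-index subgroup. In fact, for every non-abelian free group of finite rank and every subgroup of index $n \geq 2$, the ratio of the two entropies takes every value in $(1, n]$. We also show that the Ledrappier shift over a non-abelian free group has positive Rokhlin entropy, while its restrictions to subgroups of arbitrarily large index have entropy at most $\log 2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a countably infinite group and let $G \acts (X, \mu)$ be an ergodic probability-measure-preserving ({\pmp}) action. A countable Borel partition $\alpha$ of $X$ is \emph{generating} if its translates $g \alpha$, $g \in G$, generate the Borel $\sigma$-algebra modulo null sets. Writing $\sH(\alpha)$ for the Shannon entropy of $\alpha$, the \emph{Rokhlin entropy} of the action is
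$$h_G(X) = \inf \{ \sH(\alpha) : \alpha \text{ is a generating partition} \}.$$
This number equals the Kolmogorov--Sinai entropy for free actions of $\Z$ by a theorem of Rokhlin \cite{R67}, and for free actions of all amenable groups by a theorem of Seward and Tucker-Drob \cite{ST16}. Beginning with \cite{S19}, Seward developed it into an entropy theory for arbitrary countable groups.

One of the first facts in the classical theory is that the entropy of the $n^{\text{th}}$ power of a transformation is $n$ times the entropy of the transformation. For amenable groups this takes the following form.

\begin{thm*}[The subgroup formula for amenable groups, see \cite{D01}]
Let $G$ be a countably infinite amenable group, let $H$ be a subgroup of finite index, and let $G \acts (X, \mu)$ be a {\pmp} action. Then the Kolmogorov--Sinai entropy of $H \acts (X, \mu)$ is $|G : H|$ times that of $G \acts (X, \mu)$.
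\end{thm*}

Many properties of entropy are lost for non-amenable groups, but there was reason to think that this one would survive. It holds for the f-invariant, the entropy invariant for actions of free groups introduced by Bowen \cite{B10a}.

\begin{thm*}[The subgroup formula for the f-invariant, Seward 2014 \cite{S14}]
Let $G$ be a finitely generated free group, let $H$ be a subgroup of finite index, and let $G \acts (X, \mu)$ be a {\pmp} action having a generating partition of finite Shannon entropy. Then $f_H(X) = |G : H| \cdot f_G(X)$.
\end{thm*}

For Rokhlin entropy, two inequalities are immediate. Suppose that $H$ has finite index in $G$ and acts ergodically. A generating partition for $H$ is generating for $G$. Conversely, if $\alpha$ is generating for $G$ and $G = H t_1 \sqcup \cdots \sqcup H t_n$, then $\bigvee_i t_i \alpha$ is generating for $H$. Hence
\begin{equation} \label{eqn:trivial}
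h_G(X) \leq h_H(X) \leq |G : H| \cdot h_G(X).
\end{equation}
The subgroup formula is the assertion that the second inequality is an equality for free actions. This is so when $G$ is amenable, and Bowen's computation of sofic entropy \cite{B10b} shows that it is so for finite-entropy Bernoulli shifts over sofic groups. Seward studied the Rokhlin entropy of actions of finite-index subgroups in \cite{S16}, but to our knowledge the validity of the formula has remained open, even for free groups. We refer to Bowen's survey \cite{B20} for background.

We show that the formula fails for every proper finite-index subgroup of every non-abelian free group of finite rank, and that neither inequality in (\ref{eqn:trivial}) can be improved.

\begin{thm} \label{intro:main}
Let $G$ be a non-abelian free group of finite rank and let $H$ be a subgroup of finite index $n \geq 2$. For every $\rho \in (1, n]$ there is a free {\pmp} action $G \acts (X, \mu)$, with $H$ acting ergodically, such that
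$$0 < h_G(X) < \infty \qquad \text{and} \qquad h_H(X) = \rho \cdot h_G(X).$$
\end{thm}

The theorem can be restated in terms of actions of $G$ alone. It then says that Rokhlin entropy can drop when one takes the direct product with an action on a finite set.

\begin{cor} \label{intro:product}
Let $G$, $H$, and $n$ be as above and equip $G / H$ with the uniform measure. For every $\theta \in (1/n, 1]$ there is a free {\pmp} action $G \acts (X, \mu)$ with $0 < h_G(X) < \infty$ such that $G \acts X \times G / H$ is ergodic and $h_G(X \times G / H) = \theta \cdot h_G(X)$.
\end{cor}

The actions that we build for $\rho < n$ have finite factors. However, the formula already fails for some very simple mixing actions. Let $F_r$ be the free group with basis $s_1, \ldots, s_r$ and consider the compact group
$$X_r = \Big\{ x \in (\Z / 2\Z)^{F_r} : x(g) = x(g s_1) + \cdots + x(g s_r) \text{ for all } g \in F_r \Big\},$$
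equipped with Haar measure and the left shift-action. When $r = 2$ this is the free group version of Ledrappier's example \cite{L78}, which over $\Z^2$ has entropy zero. Let $H_n \leq F_r$ be the kernel of the homomorphism onto $\Z / n \Z$ that sends every $s_i$ to $1$.

\begin{thm} \label{intro:ledr}
For every $r \geq 2$ the action $F_r \acts X_r$ is free and mixing, and for every $n \geq 1$
$$0 < h_{F_r}(X_r) \leq h_{H_n}(X_r) \leq \log 2.$$
Moreover, $h_{F_2}(X_2) \geq 1 / 21888$ and $h_{F_r}(X_r) \rightarrow \log 2$ as $r \rightarrow \infty$.
\end{thm}

Thus for large $r$ the entropy is nearly the same on all of the subgroups $H_n$, although $H_n$ has index $n$.

The upper bounds in these theorems are easy, since the defining equations express every coordinate of $x$ in terms of the coordinates indexed by the subgroup. The difficulty is to bound Rokhlin entropy from below. The f-invariant is a lower bound, but since it obeys the subgroup formula it cannot witness a failure of that formula. For instance, the bound $h_{H_n}(X_r) \leq \log 2$ forces $f_{F_r}(X_r) \leq 0$.

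We prove a lower bound of a different kind (Proposition \ref{prop:path}). Given a generating partition $\alpha$, we place its translates at the vertices of a tree and let this information spread continuously along the edges. At every moment the entropy of $\alpha$ dominates an explicit expression, which measures how much is known locally about the coordinates of $x$. For $X_r$ this expression vanishes both when nothing is known and when everything is known. However, there must be a moment at which the knowledge is partial, and at that moment the spectral gap of the action forces the expression to be positive.

Several ingredients come from earlier work. Lemmas \ref{lem:fold} and \ref{lem:markov} are versions, for systems of partitions indexed by a tree, of Bowen's results that the functional defining the f-invariant decreases under splittings \cite{B10a} and is minimized by Markov partitions \cite{B10c}. We phrase them in analogy with Stallings' folds \cite{St83}. The expression in Proposition \ref{prop:path} is a form of the Bethe entropy. The idea that a barrier in this quantity obstructs local decoding, and that a one-dimensional structure (here the quotient $\Z / n \Z$) circumvents the barrier, is from the theory of low-density parity-check codes \cite{MMU08,KRU11}. Shifts defined by such codes were previously used by Austin, Bowen, and Shriver \cite{ABS} in connection with the weak Pinsker property. Finally, Seward used induced actions in \cite{S15} to compare the f-invariant with the sizes of generating partitions.

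\section{Preliminaries} \label{sec:prelim}

All probability spaces are standard, all logarithms are natural, and we ignore null sets. We write $\Borel(X)$ for the Borel $\sigma$-algebra of $X$, and we identify a partition with the $\sigma$-algebra that it generates. For a partition $\alpha$ and a set $F \subseteq G$ we put $\alpha^F = \bigvee_{g \in F} g \alpha$ and $\salg_G(\alpha) = \alpha^G$. If $\alpha$ is a finite partition (or a finite-valued function) and $\cF$ is a sub-$\sigma$-algebra, we write $\sI(\alpha ; \cF) = \sH(\alpha) - \sH(\alpha \given \cF)$. The shift-action of $G$ on a product $A^G$ is given by $(g x)(t) = x(g^{-1} t)$.

We will use Pinsker's inequality in the following form. If $\pi$ and $q$ are probability measures on a finite set and $|\psi| \leq 1$, then their Kullback--Leibler divergence satisfies
\begin{equation} \label{eqn:pinsker}
\sum_a \pi(a) \log \frac{\pi(a)}{q(a)} \geq \frac{1}{2} \Big( \int \psi \ d \pi - \int \psi \ d q \Big)^2.
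\end{equation}
In particular, if $\sigma$ is a $\{\pm 1\}$-valued function and $\cF \subseteq \cF'$, then
\begin{equation} \label{eqn:pinsker2}
\sI(\sigma ; \cF') - \sI(\sigma ; \cF) \geq \frac{1}{2} \big\| \E(\sigma \given \cF') - \E(\sigma \given \cF) \big\|_2^2.
\end{equation}

We also need the sub-additivity of Rokhlin entropy \cite{AS}. If $G \acts (X, \mu)$ is free and ergodic and $\alpha, \gamma$ are countable partitions with $\alpha \vee \gamma$ generating, then
\begin{equation} \label{eqn:subadd}
h_G(X) \leq \sH(\gamma) + \sH(\alpha \given \salg_G(\gamma)).
\end{equation}

Let $K \leq G$ have finite index. An action $G \acts W$ is \emph{induced} from $K \acts Y$ if $Y$ is a $K$-invariant subset of $W$, equipped with the normalized measure, and the sets $g Y$, $g K \in G / K$, partition $W$. Every {\pmp} action of $K$ induces an action of $G$, and induction preserves freeness and ergodicity. The following lemma is well known.

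\begin{lem} \label{lem:induce}
Let $K \leq G$ have finite index $\ell$, and let $G \acts W$ be induced from a free ergodic action $K \acts Y$. Then $h_G(W) = h_K(Y) / \ell$.
\end{lem}

\begin{proof}
Write $G = t_1 K \sqcup \cdots \sqcup t_\ell K$ and let $\zeta = \{t_1 Y, \ldots, t_\ell Y\}$. Suppose that $\alpha$ is generating for $G \acts W$. Let $\beta$ be the partition of $Y$ which records, for $y \in Y$, the pieces of $\alpha$ containing $t_1 y, \ldots, t_\ell y$. Every element of $G$ has the form $t_i k$ with $k \in K$, so $\beta$ is generating for $K \acts Y$. Also $\sH(\beta) \leq \ell \cdot \sH(\alpha \given \zeta) \leq \ell \cdot \sH(\alpha)$. Thus $h_K(Y) \leq \ell \cdot h_G(W)$.

Conversely, suppose that $\beta$ is generating for $K \acts Y$. Then $\alpha = \beta \cup \{W \setminus Y\}$ is generating for $G \acts W$ and $\sH(\alpha \given \zeta) = \sH(\beta) / \ell$. Let $A \subseteq Y$ have positive measure and set $\gamma = \{A, W \setminus A\}$. By ergodicity $Y = K A$, so $\zeta \subseteq \salg_G(\gamma)$. Now (\ref{eqn:subadd}) gives $h_G(W) \leq \sH(\gamma) + \sH(\beta) / \ell$, and $\sH(\gamma)$ can be made arbitrarily small.
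\end{proof}

The next lemma is a special case of a theorem of Seward \cite{S16}. We include a proof, which uses the random labeling argument of Ab\'{e}rt and Weiss \cite{AW13}.

\begin{lem} \label{lem:bern}
Let $G \acts (Y, \nu)$ be a free ergodic action having a finite generating partition, and let $B = (A^G, \kappa^G)$ be a Bernoulli shift with $A$ finite. Then
$$h_G(Y) \leq h_G(Y \times B) \leq h_G(Y) + \sH(\kappa).$$
\end{lem}

\begin{proof}
The second inequality is clear. For the first, let $\xi$ be a finite generating partition of $Y$, viewed as a function on $Y$. Let $\alpha$ be a generating partition of $Y \times B$ with finite entropy, and let $\epsilon > 0$. Choose a finite $F \subseteq G$ with $\sH(\xi \given \alpha^F) < \epsilon$. By passing to a finite coarsening of $\alpha$ and then approximating its pieces, we obtain a finite partition $\alpha_1$ with
\begin{equation} \label{eqn:bern}
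\sH(\alpha_1) < \sH(\alpha) + \epsilon, \qquad \sH(\xi \given \alpha_1^F) < \epsilon,
\end{equation}
and having the form $\alpha_1(y, b) = \Phi \big( (\xi(g^{-1} y), b(g))_{g \in D} \big)$ for a finite set $D \subseteq G$ and a function $\Phi$. The inequalities (\ref{eqn:bern}) are open conditions on the distribution $P$ of $(\xi(g^{-1} y), b(g))_{g \in D'}$, where $D' = F D \cup D \cup \{1_G\}$.

Let $\delta > 0$. By freeness there is a finite partition of $Y$ such that, for a set of pairs $(y, y')$ of $\nu \times \nu$-measure at least $1 - \delta$, the $2 |D'|$ points $g^{-1} y$, $g^{-1} y'$ with $g \in D'$ lie in distinct pieces. Let $\eta : Y \rightarrow A$ be the random function obtained by giving these pieces independent values with law $\kappa$, and let $P_\eta$ be the $\nu$-distribution of $(\xi(g^{-1} y), \eta(g^{-1} y))_{g \in D'}$. For each pattern $w$ we have $|\E P_\eta(w) - P(w)| \leq \delta$ and $|\E P_\eta(w)^2 - P(w)^2| \leq \delta$, so that $\E (P_\eta(w) - P(w))^2 \leq 3 \delta$. Hence for small $\delta$ there is an $\eta$ such that the partition $\alpha_2(y) = \Phi \big( (\xi(g^{-1} y), \eta(g^{-1} y))_{g \in D} \big)$ of $Y$ also satisfies (\ref{eqn:bern}). By (\ref{eqn:subadd}),
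\begin{equation*}
h_G(Y) \leq \sH(\alpha_2) + \sH(\xi \given \salg_G(\alpha_2)) < \sH(\alpha) + 2 \epsilon.\qedhere
\end{equation*}
\end{proof}

\section{Folding partitions along a tree} \label{sec:fold}

In this section we establish the general lower bound for Rokhlin entropy. Throughout, $G$ acts on a tree $T$, freely on both the vertices and the edges, with finitely many orbits. We refer to vertices and edges as \emph{cells}. The symbols $\sum_v$ and $\sum_e$ denote sums over representatives of the orbits of vertices and of edges, respectively.

Fix an ergodic {\pmp} action $G \acts (X, \mu)$. Let $Z = [0, 1]^G$ be the Bernoulli shift whose base is Lebesgue measure, set $\Omega = X \times Z$, and let $\cZ \subseteq \Borel(\Omega)$ be the $\sigma$-algebra coming from $Z$. We regard partitions of $X$ and functions on $X$ as being defined on $\Omega$. The only role of $Z$ will be to turn a discrete process into a continuous one.

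\begin{defn}
A \emph{system} is a family $\gamma = (\gamma_c)$ of finite-entropy partitions of $\Omega$, indexed by the cells of $T$, such that $\gamma_{g c} = g \gamma_c$ for all $g \in G$ and $\gamma_e \subseteq \gamma_v \vee \cZ$ whenever $v$ is an endpoint of $e$. Its \emph{characteristic} is
$$\chi(\gamma) = \sum_v \sH(\gamma_v \given \cZ) - \sum_e \sH(\gamma_e \given \cZ).$$
A \emph{system on $X$} is a system $\beta$ consisting of partitions of $X$, with $\beta_e \subseteq \beta_v$ whenever $v$ is an endpoint of $e$. Such a system is \emph{generating} if the partitions $\beta_v$ together generate $\Borel(X)$. It is \emph{Markov} if for every edge $e$ the two $\sigma$-algebras obtained by joining the $\beta_v$ over the two components of $T \setminus e$ are independent relative to $\beta_e$.
\end{defn}

For a system on $X$, the conditioning on $\cZ$ has no effect. The cell-by-cell join $\gamma \vee \beta$ of two systems is again a system.

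Let $\beta$ be a system on $X$ and let $e$ be an edge, oriented from $u$ to $w$. The \emph{fold} of $\beta$ along $e$ is the family $\beta'$ given by
$$\beta'_{g e} = \beta_{g u}, \qquad \beta'_{g w} = \beta_{g w} \vee \beta_{g u} \qquad (g \in G),$$
and $\beta'_c = \beta_c$ for all other cells. This is well-defined because the action on $T$ is free, and it is again a system on $X$.

\begin{lem} \label{lem:fold}
If $\beta'$ is a fold of $\beta$ then $\chi(\gamma \vee \beta') \leq \chi(\gamma \vee \beta)$ for every system $\gamma$. In particular $\chi(\beta') \leq \chi(\beta)$.
\end{lem}

\begin{proof}
Set $\delta = \gamma \vee \beta$. In passing to $\gamma \vee \beta'$ only the orbits of $w$ and $e$ are affected, and both $\delta_w$ and $\delta_e$ get joined with $\beta_u$. Since $\delta_e \subseteq \delta_w \vee \cZ$,
\begin{equation*}
\chi(\gamma \vee \beta') - \chi(\delta) = \sH(\beta_u \given \delta_w \vee \cZ) - \sH(\beta_u \given \delta_e \vee \cZ) \leq 0.\qedhere
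\end{equation*}
\end{proof}

List representatives of the finitely many orbits of oriented edges, and repeat this list periodically. Folding $\beta$ along these edges in turn produces the \emph{folding sequence} of $\beta$. During each period, the partition at each vertex is passed to all of the incident edges and adjacent vertices. Consequently, if $\beta$ is generating then at every cell the partitions of the folding sequence increase to $\Borel(X)$.

\begin{lem} \label{lem:markov}
If $\beta$ is a generating Markov system on $X$, then $\chi(\gamma \vee \beta) \geq \chi(\beta)$ for every system $\gamma$.
\end{lem}

\begin{proof}
Let $\beta'$ be the fold of $\beta$ along the edge $e$ from $u$ to $w$. The Markov property gives $\sH(\beta_u \given \beta_w) = \sH(\beta_u \given \beta_e)$, so the computation in Lemma \ref{lem:fold} shows that $\chi(\beta') = \chi(\beta)$.

We check that $\beta'$ is Markov. At an edge outside of the orbit of $e$, the fold changes neither the edge partition nor the $\sigma$-algebras of the two sides. At $e$ itself, let $\cA_u$ and $\cA_w$ be the $\sigma$-algebras for $\beta$ of the sides containing $u$ and $w$. For $\beta'$ they become $\cA_u$ and $\cA_w \vee \beta_u$. These are independent relative to $\beta'_e = \beta_u$, because $\cA_u$ and $\cA_w$ are independent relative to $\beta_e$ and $\beta_e \subseteq \beta_u \subseteq \cA_u$. The translates of $e$ are handled by equivariance.

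So the folding sequence $(\beta^i)$ of $\beta$ satisfies $\chi(\beta^i) = \chi(\beta)$ for all $i$. By Lemma \ref{lem:fold},
$$\chi(\gamma \vee \beta) \geq \chi(\gamma \vee \beta^i) = \chi(\beta) + \sum_v \sH(\gamma_v \given \beta^i_v \vee \cZ) - \sum_e \sH(\gamma_e \given \beta^i_e \vee \cZ).$$
For every cell $c$ the $\sigma$-algebras $\beta^i_c \vee \cZ$ increase to $\Borel(\Omega)$ and $\sH(\gamma_c) < \infty$. Hence both sums tend to $0$.
\end{proof}

We now come to the main result of this section.

\begin{prop} \label{prop:path}
Let $\beta$ be a generating Markov system of finite partitions of $X$, and let $\alpha$ be a generating partition for $G \acts (X, \mu)$ with $\sH(\alpha) < \infty$. Then there are sub-$\sigma$-algebras $\cO^t_c \subseteq \Borel(\Omega)$, for cells $c$ and $t \in [0, \infty)$, with the following properties.
\begin{enumerate}
\item[\rm (i)] $\cO^0_c = \cZ$, $\cO^t_{g c} = g \cO^t_c$, and $\cO^t_e \subseteq \cO^t_v$ whenever $v$ is an endpoint of $e$.
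\item[\rm (ii)] For every vertex $v$, bounded Borel $\sigma : X \rightarrow \R$, and continuous $\Phi : \R \rightarrow \R$, the function $t \mapsto \E \, \Phi(\E(\sigma \given \cO^t_v))$ is continuous and tends to $\E \, \Phi(\sigma)$ as $t \rightarrow \infty$.
\item[\rm (iii)] For every $t$,
$$\sH(\alpha) \geq \sum_v \sI(\beta_v ; \cO^t_v) - \sum_e \sI(\beta_e ; \cO^t_e).$$
\end{enumerate}
Furthermore, $\sH(\alpha) \geq \chi(\beta)$.
\end{prop}

\begin{proof}
Fix a vertex $o$. Let $\alpha^0$ be the system of trivial partitions. Let $\alpha^1$ be the system with $\alpha^1_{g o} = g \alpha$ for $g \in G$ and with trivial partitions at all other cells, and let $\alpha^1, \alpha^2, \ldots$ be its folding sequence. Since $\chi(\alpha^1) = \sH(\alpha)$, Lemma \ref{lem:fold} shows that $\chi(\alpha^i) \leq \sH(\alpha)$ for all $i \geq 0$. Also $\alpha^i_c$ increases to $\Borel(X)$ for every cell $c$.

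We interpolate between $\alpha^i$ and $\alpha^{i+1}$ by making a random portion of the changes. Set $C_0 = \{o\}$. For $i \geq 1$ set $C_i = \{e, w\}$, where $\alpha^{i+1}$ is the fold of $\alpha^i$ along the edge $e$ from $u$ to $w$. Let $t = i + s$ with $0 \leq s < 1$. For $c \in C_i$ and $g \in G$, let $\gamma^t_{g c}$ be the partition of $\Omega$ which divides the set $\{(x, z) : z(g) < s\}$ according to $\alpha^{i+1}_{g c}$ and divides its complement according to $\alpha^i_{g c}$. For every other cell set $\gamma^t_c = \alpha^i_c = \alpha^{i+1}_c$.

The family $\gamma^t$ is equivariant. It is a system because, for each fixed $z$, the cells $g e$ and $g w$ are changed together, vertex partitions only become finer, and $\alpha^{i+1}_{g e} = \alpha^i_{g u}$. Since $\cZ$ is independent of $\Borel(X)$,
$$\chi(\gamma^t) = (1 - s) \chi(\alpha^i) + s \chi(\alpha^{i+1}) \leq \sH(\alpha).$$

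Set $\cO^t_c = \gamma^t_c \vee \cZ$. Then (i) is clear. By the same independence,
$$\E \, \Phi(\E(\sigma \given \cO^t_v)) = (1 - s) \, \E \, \Phi(\E(\sigma \given \alpha^i_v)) + s \, \E \, \Phi(\E(\sigma \given \alpha^{i+1}_v)),$$
so (ii) follows from the martingale convergence theorem. Next, Lemma \ref{lem:markov} gives
$$\chi(\beta) \leq \chi(\gamma^t \vee \beta) = \chi(\gamma^t) + \sum_v \sH(\beta_v \given \cO^t_v) - \sum_e \sH(\beta_e \given \cO^t_e).$$
Rearranging this and using $\chi(\gamma^t) \leq \sH(\alpha)$ yields (iii). Finally, $\sH(\beta_c \given \cO^t_c) \rightarrow 0$ as $t \rightarrow \infty$ for every cell $c$, so the right-hand side of (iii) tends to $\chi(\beta)$.
\end{proof}

The last assertion of the proposition corresponds to the familiar fact that the f-invariant is at most the Rokhlin entropy. We will do better by using (iii) at an intermediate time.

\section{Parity check shifts} \label{sec:shifts}

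Let $G$ be a free group with a finite basis $S$, and let $S = S_1 \sqcup \cdots \sqcup S_p$ be a partition with $|S_j| \geq 2$ for all $j$.

\begin{defn}
The \emph{parity check shift} associated with $S_1, \ldots, S_p$ is the shift-action of $G$ on the compact group
$$X = \Big\{ x \in (\Z / 2 \Z)^G : x(g) + \sum_{s \in S_j} x(g s) = 0 \text{ for all } g \in G \text{ and } 1 \leq j \leq p \Big\},$$
equipped with its Haar probability measure $\mu$.
\end{defn}

The shift $X_r$ from the introduction is the case $p = 1$. Let $T$ be the bipartite graph whose vertices are the \emph{sites} $g \in G$ and the \emph{checks} $(g, j) \in G \times \{1, \ldots, p\}$, where $(g, j)$ is adjacent to $g$ and to $g s$ for each $s \in S_j$. Contracting the edges that join $g$ to $(g, j)$ produces the Cayley tree of $G$, so $T$ is a tree. Left multiplication is a free action of $G$ on the cells of $T$ with finitely many orbits. Every check has degree at least $3$, and $X$ consists of the labelings of the sites that sum to $0$ around every check.

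For a site $g$ and an edge $e$ incident to $g$, let $\beta_g = \beta_e$ be the partition of $X$ according to the value of $x(g)$. For a check $c$, let $\beta_c$ be the join of $\beta_g$ over the neighbors $g$ of $c$.

\begin{lem} \label{lem:basic}
With the above notation:
\begin{enumerate}
\item[\rm (i)] the restriction of $x$ to the neighbors of a check is uniformly distributed on the words of sum $0$;
\item[\rm (ii)] $\beta$ is a generating Markov system on $X$, and $\chi(\beta) = (1 - p) \log 2$;
\item[\rm (iii)] $G \acts (X, \mu)$ is mixing and free.
\end{enumerate}
\end{lem}

\begin{proof}
(i). Start with a word of sum $0$ on the neighbors of a check $c$, and visit the other checks in order of their distance from $c$. When a check is visited exactly one of its neighbors has been labeled, so the others can be labeled to make the sum $0$. Thus restriction maps $X$ onto the group of words of sum $0$, and it must take Haar measure to Haar measure.

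(ii). Clearly $\beta$ is a generating system. Let $e$ join the site $g$ to the check $c$. Let $A$ be the set of sites in the component of $T \setminus e$ containing $g$, and let $A' = (G \setminus A) \cup \{g\}$. The $\sigma$-algebras of the two sides of $e$ are generated by the restrictions of $x$ to $A$ and to $A'$. The neighbors of any check lie entirely in $A$ or entirely in $A'$. So the subgroup $\{x \in X : x(g) = 0\}$ is the direct product of its projections to $A$ and $A'$. Hence the two restrictions are independent on this subgroup, and by translation they are independent on its other coset. This is the Markov property. By (i),
$$\chi(\beta) = \log 2 + \sum_j |S_j| \log 2 - \sum_j (|S_j| + 1) \log 2 = (1 - p) \log 2.$$

(iii). Let $c$ be a check with neighbors $g_1, \ldots, g_d$, and let $A_i$ be the set of sites in the component of $T \setminus c$ containing $g_i$. Given $x, x' \in X$, use (i) to pick $x'' \in X$ with $x''(g_3) = x(g_1) + x'(g_2)$. The labeling which equals $x$ on $A_1$, $x'$ on $A_2$, $x''$ on $A_3$, and $0$ elsewhere belongs to $X$. So the projection of $X$ to $A_1 \cup A_2$ is the product of its projections to $A_1$ and $A_2$, and the restrictions of $x$ to $A_1$ and $A_2$ are independent. If $F \subseteq G$ is finite then, for all but finitely many $g$, the sets $F$ and $g F$ lie in different components of the complement of some check. This proves mixing.

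Every $g \neq 1_G$ has infinite order and therefore acts as a mixing transformation. Its set of fixed points is invariant, hence null or conull, and it cannot be conull since $\mu$ is not a point mass.
\end{proof}

As before let $\Omega = X \times [0, 1]^G$. For a function $\phi$ on $\Omega$ and a site $g$, write $\phi_g(\omega) = \phi(g^{-1} \omega)$. The next lemma is the form in which we use the spectral gap.

\begin{lem} \label{lem:gap}
If $\phi \in L^2(\Omega)$ and $c$ is a check with neighbors $g_1, \ldots, g_d$, then
$$\Var(\phi_{g_1} + \cdots + \phi_{g_d}) \leq 4 (d - 1) \Var(\phi).$$
\end{lem}

\begin{proof}
The non-trivial characters of $X$ form an orthonormal basis of the mean-zero functions on $X$, and $G$ permutes them. Their stabilizers are finite by mixing, hence trivial. So the Koopman representation on the mean-zero functions on $X$ is a multiple of the regular representation $\lambda$. The same is true for $[0, 1]^G$, and therefore for $\Omega$.

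We may assume that $c = (1_G, j)$. It then suffices to bound the norm of $\sum_{s \in S_j \cup \{1_G\}} \lambda(s)$ by $2 \sqrt{d - 1}$. This operator is the biadjacency operator of the bipartite graph on two copies of $G$ in which $g$ is joined to $s g$ for each $s \in S_j \cup \{1_G\}$. The components of that graph are $d$-regular trees, and the adjacency operator of the $d$-regular tree has norm $2 \sqrt{d - 1}$ \cite{K59}.
\end{proof}

\section{Two lower bounds} \label{sec:lower}

Let $G \acts (X, \mu)$ be a parity check shift and let $\alpha$ be any generating partition with $\sH(\alpha) < \infty$. Apply Proposition \ref{prop:path} to $\alpha$ and the system $\beta$ of Section \ref{sec:shifts}. We suppress the time $t$ from the notation. For a site $g$ set
$$\sigma_g = (-1)^{x(g)}, \qquad M_g = \E(\sigma_g \given \cO_g),$$
and abbreviate $M = M_{1_G}$. Then $M_g(\omega) = M(g^{-1} \omega)$. By Proposition \ref{prop:path}.(ii), each of $\E |M|$ and $\E M^2$ is a continuous function of $t$ which starts at $0$ and tends to $1$.

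The checks $c_j = (1_G, j)$ represent the orbits of checks, and the edges incident to them represent the orbits of edges. So at every time
\begin{equation} \label{eqn:main}
\sH(\alpha) \geq \sI(\sigma_{1_G} ; \cO_{1_G}) + \sum_{j = 1}^p \Big( \sI(\beta_{c_j} ; \cO_{c_j}) - \sum_{e \ni c_j} \sI(\beta_e ; \cO_e) \Big).
\end{equation}
When discussing a fixed check $c$, we let $d$ be its degree, $g_1, \ldots, g_d$ its neighbors, and $e_i$ the edge joining $c$ to $g_i$. We then write
$$\sigma_i = \sigma_{g_i}, \qquad M_i = M_{g_i}, \qquad m_i = \E(\sigma_i \given \cO_{e_i}), \qquad y_i = \E(\sigma_i \given \cO_c).$$
Note that $\sigma_1 \cdots \sigma_d = 1$, and that any $d - 1$ of the $\sigma_i$ are independent and uniform.

For the first bound we stop when the coordinates are half known.

\begin{prop} \label{prop:pos}
If $p = 1$ and $d = |S| + 1$, then
$$h_G(X) \geq \frac{(d - 2)^4}{32 \, d^2 (d - 1)^2 (2 d^2 + 1)}.$$
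\end{prop}

\begin{proof}
Choose a time at which $\E |M| = 1/2$, and let $c = c_1$. For $1 \leq k \leq d$ set
$$D_k = \sum_{i \neq k} \sH(\sigma_i \given \cO_c) - \sH \big( (\sigma_i)_{i \neq k} \given \cO_c \big).$$
The signs $\sigma_i$, $i \neq k$, are independent and determine $\beta_c$. Therefore $\sI(\beta_c ; \cO_c) = D_k + \sum_{i \neq k} \sI(\sigma_i ; \cO_c)$. Also $\sI(\sigma_{1_G} ; \cO_{1_G}) = \sI(\sigma_k ; \cO_{g_k})$ by equivariance. Averaging these two identities over $k$ and substituting into (\ref{eqn:main}), we obtain
\begin{align*}
\sH(\alpha) \geq \frac{1}{d} \sum_{k = 1}^d \Big[ D_k & + (d - 1) \big( \sI(\sigma_k ; \cO_c) - \sI(\sigma_k ; \cO_{e_k}) \big)\\
 & + \big( \sI(\sigma_k ; \cO_{g_k}) - \sI(\sigma_k ; \cO_{e_k}) \big) \Big].
\end{align*}
Define
$$A_k = \Big\| y_k - \prod_{i \neq k} y_i \Big\|_2, \qquad B_k = \| y_k - m_k \|_2, \qquad C_k = \| M_k - m_k \|_2.$$
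The number $D_k$ is the expected divergence of the conditional law of $(\sigma_i)_{i \neq k}$ given $\cO_c$ from the product of its marginals. The function $\prod_{i \neq k} \sigma_i$ has mean $y_k$ under the first law and mean $\prod_{i \neq k} y_i$ under the second. So $D_k \geq A_k^2 / 2$ by (\ref{eqn:pinsker}). Applying (\ref{eqn:pinsker2}) to the other two terms gives
$$\sum_k (A_k^2 + B_k^2 + C_k^2) \leq 2 d \cdot \sH(\alpha).$$
The functions $M_i$ and $y_i$ are bounded by $1$, so $\| M_k - \prod_{i \neq k} M_i \|_1 \leq A_k + \sum_i (B_i + C_i)$. Summing over $k$ and using the Cauchy--Schwarz inequality,
\begin{equation} \label{eqn:pos1}
\sum_k \Big\| M_k - \prod_{i \neq k} M_i \Big\|_1 \leq \sum_k (A_k + d B_k + d C_k) \leq \sqrt{d + 2 d^3} \cdot \sqrt{2 d \cdot \sH(\alpha)}.
\end{equation}

We now bound the same sum from below. Let $R$ be the average of $\E |M_i M_j|$ over all pairs $i \neq j$. Lemma \ref{lem:gap}, applied to $\phi = |M|$, says that
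$$d \cdot \Var |M| + d (d - 1) (R - 1/4) \leq 4 (d - 1) \Var |M|.$$
Since $\Var |M| \leq 1/4$, we find that $R \leq \frac{1}{4} + \frac{3 d - 4}{4 d (d - 1)}$. As $d \geq 3$, the product $\prod_{i \neq k} |M_i|$ is at most the average of $|M_i M_j|$ over the pairs that avoid $k$. Hence $\sum_k \E \prod_{i \neq k} |M_i| \leq d R$ and
\begin{equation} \label{eqn:pos2}
\sum_k \Big\| M_k - \prod_{i \neq k} M_i \Big\|_1 \geq \frac{d}{2} - d R \geq \frac{(d - 2)^2}{4 (d - 1)}.
\end{equation}
Comparing (\ref{eqn:pos1}) with (\ref{eqn:pos2}) shows that $\sH(\alpha)$ is at least the stated bound.
\end{proof}

For the second bound we wait until the coordinates are almost completely known. The first term in (\ref{eqn:main}) is then close to $\log 2$. On the other hand, a check of large degree still has many uncertain neighbors, and this will prevent the other terms from being very negative.

\begin{prop} \label{prop:long}
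For every $p \geq 1$ and $\epsilon > 0$ there is $k \geq 2$ with the following property. If $|S_j| \geq k$ for all $1 \leq j \leq p$, then the associated parity check shift satisfies $h_G(X) \geq \log 2 - \epsilon$.
\end{prop}

\begin{proof}
Let $0 < \eta < 1$, set $\phi = 1 - M^2$, and choose a time at which $\E \phi = \eta$. Write $b(s) = - s \log s - (1 - s) \log (1 - s)$. Since $1 - |M| \leq \phi$ and $b$ is concave and increasing on $[0, 1/2]$,
\begin{equation} \label{eqn:long1}
\sI(\sigma_{1_G} ; \cO_{1_G}) = \log 2 - \E \, b \Big( \frac{1 - |M|}{2} \Big) \geq \log 2 - b(\eta / 2).
\end{equation}

Fix a check $c = c_j$, which has degree $d > k$. Let $\pi$ be the conditional law of $\bar{\sigma} = (\sigma_1, \ldots, \sigma_d)$ given $\cO_c$, and let $q$ be the product measure on $\{\pm 1\}^d$ whose coordinates have means $m_1, \ldots, m_d$. Both are $\cO_c$-measurable. The measure $\pi$ is supported on the set of words with product $1$, and this set has $q$-measure $(1 + \prod_i m_i) / 2$. So the conditional Jensen inequality gives
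$$\sH(\beta_c \given \cO_c) - \sum_i \sH(\sigma_i \given \cO_{e_i}) = \E \log \frac{q(\bar{\sigma})}{\pi(\bar{\sigma})} \leq \E \log \frac{1 + \prod_i m_i}{2}.$$
As $\sH(\beta_c) - \sum_i \sH(\sigma_i) = - \log 2$, it follows that
\begin{equation} \label{eqn:long2}
\sI(\beta_c ; \cO_c) - \sum_i \sI(\sigma_i ; \cO_{e_i}) \geq - \E \log \Big( 1 + \prod_i m_i \Big) \geq - \E \prod_i |m_i|.
\end{equation}

It remains to show that this last expectation is small. Set $\phi_i = 1 - M_i^2$ and $\psi_i = 1 - m_i^2$. Since $m_i = \E(M_i \given \cO_{e_i})$, we have $\E(\phi_i \given \cO_{e_i}) \leq \psi_i$. Consider the averages
$$U = \frac{1}{d} \sum_i \phi_i, \qquad V = \frac{1}{d} \sum_i \phi_i \cdot 1_{\{\psi_i < \eta^2\}}.$$
We have $\E U = \eta$ and $\Var(\phi) \leq \eta$, so Lemma \ref{lem:gap} gives $\Var(U) \leq 4 \eta / d$. The event $\{\psi_i < \eta^2\}$ lies in $\cO_{e_i}$, so $\E V \leq \eta^2$. By the inequalities of Chebyshev and Markov,
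$$\Prb(U < \eta / 2) \leq \frac{16}{\eta d}, \qquad \Prb(V > \eta / 4) \leq 4 \eta.$$
Outside of these two events $U - V \geq \eta / 4$. Since $\phi_i \leq 1$, there are then at least $\eta d / 4$ indices $i$ with $\psi_i \geq \eta^2$, and hence $\prod_i |m_i| \leq \exp(- \frac{1}{2} \sum_i \psi_i) \leq \exp(- \eta^3 d / 8)$. Combining this with (\ref{eqn:main}), (\ref{eqn:long1}), and (\ref{eqn:long2}), we conclude that
$$\sH(\alpha) \geq \log 2 - b(\eta / 2) - p \Big( 4 \eta + \frac{16}{\eta k} + e^{- \eta^3 k / 8} \Big).$$
The right-hand side does not depend on $\alpha$, and it exceeds $\log 2 - \epsilon$ if we first take $\eta$ small and then take $k$ large.
\end{proof}

\section{The failure of the subgroup formula} \label{sec:main}

We can now prove the two theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{intro:ledr}]
The action $F_r \acts X_r$ is the parity check shift with $p = 1$. It is free and mixing by Lemma \ref{lem:basic}, so every $H_n$ acts ergodically. Proposition \ref{prop:pos} shows that $h_{F_r}(X_r) > 0$, and for $r = 2$ its bound is $1 / (32 \cdot 9 \cdot 4 \cdot 19) = 1 / 21888$.

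Let $g \in F_r$ and choose $0 \leq i < n$ so that $g$ maps to $-i$ in $\Z / n \Z$. Applying the defining equation $i$ times expresses $x(g)$ as the sum of $x(g w)$ over all positive words $w$ of length $i$, and each such $g w$ lies in $H_n$. So the two-piece partition given by $x(1_G)$ is generating for $H_n$. Together with (\ref{eqn:trivial}) this gives $h_{F_r}(X_r) \leq h_{H_n}(X_r) \leq \log 2$. The convergence $h_{F_r}(X_r) \rightarrow \log 2$ now follows from Proposition \ref{prop:long}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
For $\rho = n$ we can use any non-trivial Bernoulli shift with finite base. Its restriction to $H$ is a Bernoulli shift with $n$ times the base entropy, and over free groups the Rokhlin entropy of such a shift equals its base entropy \cite{B10a}.

So assume that $1 < \rho < n$. We will first realize $\rho$ on a subgroup of large rank and then induce. Let $N$ be the intersection of the conjugates of $H$, set $Q = G / N$, and let $\pi : G \rightarrow Q$ be the quotient map. Choose $\epsilon > 0$ with $\log 2 < \rho (\log 2 - \epsilon)$, and let $k$ be given by Proposition \ref{prop:long} for this $\epsilon$ and $p = |Q|$.

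\begin{claim} \label{claim1}
There is a finite-index subgroup $K \leq G$ having a basis $S$ such that $S_q = S \cap \pi^{-1}(q)$ contains at least $k$ elements for every $q \in Q$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $\ell > (k + 1) |Q|$ be a prime and let $K$ be the kernel of a homomorphism from $G$ onto $\Z / \ell \Z$. The index of $K N$ divides both $\ell$ and $|Q|$, so $\pi(K) = Q$. Since $G$ is non-abelian, Schreier's index formula shows that $K$ has rank greater than $\ell$. From any basis of $K$ select at most $|Q|$ elements whose images generate $Q$. We may multiply each of the remaining basis elements by an arbitrary word in the selected ones and still have a basis. In this way we can prescribe the images of the remaining elements, and there are more than $k |Q|$ of them.
\end{proof}

Set $L = H \cap K$. Since $N K = G$ we have $H K = G$, and hence $|K : L| = n$ and $|H : L| = |G : K|$. Let $K \acts Y_0$ be the parity check shift associated with the partition $(S_q)_{q \in Q}$ of $S$.

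\begin{claim} \label{claim2}
$\log 2 - \epsilon \leq h_K(Y_0) \leq h_L(Y_0) \leq \log 2$.
\end{claim}

\begin{proof}[Proof of Claim]
The first inequality holds by our choice of $k$ and the second by (\ref{eqn:trivial}). For $g \in K$ put $q = \pi(g)^{-1}$. Every $x \in Y_0$ satisfies $x(g) = \sum_{s \in S_q} x(g s)$, and each of these elements $g s$ lies in $N \cap K \subseteq L$. So the two-piece partition given by $x(1_G)$ is generating for $L$.
\end{proof}

\begin{claim} \label{claim3}
There is a free mixing action $K \acts Y$ with $0 < h_K(Y) < \infty$ and $h_L(Y) = \rho \cdot h_K(Y)$.
\end{claim}

\begin{proof}[Proof of Claim]
For $u > 0$ let $B_u$ be a Bernoulli shift over $K$ whose base is finite and has entropy $u$, and set $Y_u = Y_0 \times B_u$. Each $Y_u$ is free and mixing. Bernoulli shifts over $K$ with equal base entropy are isomorphic, by Ornstein's theorem and its extension by Stepin to groups containing $\Z$ \cite{O70,St75}. So $Y_{u + u'} \cong Y_u \times B_{u'}$. As an action of $L$, the shift $B_{u'}$ is Bernoulli with base entropy $n u'$. Lemma \ref{lem:bern} therefore gives
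$$0 \leq h_K(Y_{u + u'}) - h_K(Y_u) \leq u', \qquad 0 \leq h_L(Y_{u + u'}) - h_L(Y_u) \leq n u'.$$
Thus $h_K(Y_u)$ is positive and finite, and $u \mapsto h_L(Y_u) / h_K(Y_u)$ is continuous on $[0, \infty)$. Its value at $0$ is less than $\rho$ by Claim \ref{claim2}.

Now take the tree $T$ and the system $\beta$ associated with $Y_0$, and refine the partition at each site $g$ by the $g$-coordinate of $B_u$. This is a generating Markov system on $Y_u$. By Lemma \ref{lem:basic}.(ii) its characteristic with respect to $K$ is $u + (1 - p) \log 2$. Every $K$-orbit of cells splits into $n$ orbits of $L$, so its characteristic with respect to $L$ is $n$ times as large. The last assertion of Proposition \ref{prop:path}, applied to $L$, gives
$$h_L(Y_u) \geq n \big( u + (1 - p) \log 2 \big), \qquad \text{while} \qquad h_K(Y_u) \leq u + \log 2.$$
Since $\rho < n$, the ratio exceeds $\rho$ for large $u$. By the intermediate value theorem it equals $\rho$ for some $u$, and we take $Y = Y_u$.
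\end{proof}

Let $G \acts X$ be the free action induced from $K \acts Y$. As $H K = G$, the group $H$ permutes the translates of $Y$ transitively, and the stabilizer of $Y$ in $H$ is $L$. So $H \acts X$ is induced from $L \acts Y$, and in particular it is ergodic. Two applications of Lemma \ref{lem:induce} give
\begin{equation*}
h_H(X) = \frac{h_L(Y)}{|H : L|} = \frac{\rho \cdot h_K(Y)}{|G : K|} = \rho \cdot h_G(X),
\end{equation*}
and $h_G(X)$ is positive and finite by Claim \ref{claim3}.
\end{proof}

\section{Further results and discussion} \label{sec:discuss}

We first deduce the statement about products with finite actions.

\begin{proof}[Proof of Corollary \ref{intro:product}]
Apply Theorem \ref{intro:main} with $\rho = n \theta$. The action $G \acts X \times G / H$ is induced from the action of $H$ on $X \times \{H\}$. So it is ergodic, and Lemma \ref{lem:induce} gives $h_G(X \times G / H) = h_H(X) / n = \theta \cdot h_G(X)$.
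\end{proof}

This should be compared with Lemma \ref{lem:bern}, which says that an independent Bernoulli shift can never lower the entropy of these actions.

A finite-valued stationary process indexed by $\Z$ has entropy zero precisely when its present is determined by its past. Free groups also carry invariant total orders, but the corresponding statement for Rokhlin entropy is false.

\begin{cor}
Let $r \geq 2$. There are a left-invariant total order $<$ on $F_r$, a free mixing action of $F_r$ with positive Rokhlin entropy, and a two-piece generating partition $\xi$ such that $\xi \subseteq \bigvee_{g < 1} g \xi$.
\end{cor}

\begin{proof}
Let $\tau : F_r \rightarrow \Z$ be the homomorphism sending every $s_i$ to $-1$. Its kernel is a free group and thus has a left-invariant total order. Declare $g < g'$ if $\tau(g) < \tau(g')$, or if $\tau(g) = \tau(g')$ and $g^{-1} g'$ is positive in the kernel. This order is left-invariant and $s_i < 1$ for all $i$. If $\xi$ is the partition of $X_r$ given by the identity coordinate, then $\xi \subseteq \bigvee_i s_i \xi$. Now apply Theorem \ref{intro:ledr}.
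\end{proof}

Our arguments leave several questions open. Theorem \ref{intro:main} and (\ref{eqn:trivial}) determine the possible ratios $h_H(X) / h_G(X)$ apart from the endpoint $1$, and we do not know whether $0 < h_H(X) = h_G(X) < \infty$ can occur when $H$ is a proper finite-index subgroup. We also do not know the exact value of $h_{F_2}(X_2)$, and we made no effort to optimize the constant in Proposition \ref{prop:pos}. Lastly, Proposition \ref{prop:path} depends on a free action on a tree. It would be interesting to know whether the subgroup formula fails for every non-amenable group that has a proper subgroup of finite index and a free ergodic action of positive Rokhlin entropy.

\end{document}
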